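\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\PP}{\mathbf P}
\newcommand{\cO}{\mathcal O}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sect}[1]{\bigskip\bigskip\noindent{\bf \S #1.}\ }
\newcommand{\sub}[1]{\bigskip\centerline{\bf #1}\nopagebreak\medskip}
\newcommand{\head}[1]{\medskip\noindent{\bf #1.}\ }
\newcommand{\pf}{\head{Proof}}
\newcommand{\qed}{\hfill$\blacksquare$\medskip}

\begin{document}

\begin{center}
{\large POSITIVE HOLOMORPHIC CHAINS AND THE\\[3pt]
UNDECIDABILITY OF THE POSITIVE HODGE QUESTION}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
We prove that no algorithm decides which rational homology classes of a projective manifold contain positive holomorphic $p$-chains. This holds for each $p\ge1$, for absolute and for relative classes, on a fixed projective bundle over a product of projective spaces. In fact every recursively enumerable set of integers occurs as the set of effective members of a quadratic family of positive classes.

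\smallskip\noindent
For $p\ge 2$ we then show that nefness and bigness are undecidable as well. Our construction also gives the undecidability of the stability of a homology class in the Plateau problem, and of the existence of a compact curve in a quasi-projective manifold.
\end{abstract}

\sect{1. Introduction}
This paper has two parts. The first concerns the positive version of the Relative Hodge Question of Harvey and Lawson [HL]. Given a compact K\"ahler manifold $X$ and a compact real submanifold $M$ of dimension $2p-1$, possibly empty, one wants to recognize {\sl the classes in $H_{2p}(X,M)$ that contain a positive holomorphic chain.} We allow rational coefficients, as in the Hodge conjecture and in [HL, Theorem 1.11], and we prove that this problem is algorithmically undecidable. The second part proves the same for the interior of the cone of effective classes and for its dual cone.

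We begin with $M=\emptyset$ and $X$ projective. A positive holomorphic $p$-chain is then an effective algebraic $p$-cycle. A class in $H_{2p}(X;\Q)$ will be called {\bf effective} if some positive integer multiple of it contains such a chain. The closure of the cone spanned by these classes in $H_{2p}(X;\R)$ consists of the {\bf pseudoeffective} classes. They are all {\bf positive} in the sense of [HL], that is, non-negative on every closed real form whose $(p,p)$-component is weakly positive.

Call $X$ {\bf elementary} if it is the projectivization of a vector bundle over a product of projective spaces, the bundle being defined over $\Q$. Such a manifold is rational and its integral cohomology ring is generated by divisors. Every integral class on it therefore contains a holomorphic chain, and only the signs of the coefficients are at issue. By a {\bf quadratic family} we mean a sequence $a+tb+t^2c$, $t\in\Z$, where $a,b,c$ are fixed integral classes. Recall that a set $S\subset\Z$ is {\bf recursively enumerable} if some algorithm lists its elements, and that there are such sets for which membership is undecidable.

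\head{THEOREM 1.1} {\sl Let $S\subset\Z$ be recursively enumerable and let $p\geq1$. There exist an elementary manifold $X$ and a quadratic family of pseudoeffective classes $\tau_t\in H_{2p}(X;\Z)$ such that
$$\tau_t\ \text{is effective}\quad\Longleftrightarrow\quad t\in S.$$
In particular, there is an elementary manifold on which no algorithm decides whether a given positive class of dimension $2p$ is effective.}

\head{Note 1.2} The theorem is sharp. On an elementary manifold one can decide whether a given integral class itself contains a positive chain, by applying elimination theory to a Chow variety. Running through the multiples shows that the effective classes form a recursively enumerable set. Hence no other sets $S$ can occur.

When $S$ is undecidable its complement is not recursively enumerable. So there is no system of finite, mechanically checkable obstructions which accounts for all the non-effective classes on $X$. For $p=1$ our manifold has $b_2(X)=12$, whatever the set $S$.

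\head{Remark 1.3} It has long been known that positivity does not imply effectivity. Examples are given by Mumford's ruled surface [Ha, I.10.6] and by Lawson's abelian varieties [L]. Babaee and Huh [BH] found closed strongly positive currents, with algebraic class, which are not limits of positive chains. Each of these results refutes a particular criterion, whereas Theorem 1.1 excludes every algorithmic one.

For chains with arbitrary signs the opposite is expected. Simpson [Si] showed that the Hodge conjecture makes the algebraicity of a class decidable over $\overline\Q$. See also [PTL].

\medskip
The same phenomenon occurs in the presence of a boundary, even the simplest one.

\head{THEOREM 1.4} {\sl Let $X$ and $\tau_t$ be as in Theorem 1.1. Let $\Delta$ be a closed ball in a complex $p$-plane of a coordinate chart, and set $M=\partial\Delta$. The classes $[\Delta]+\tau_t\in H_{2p}(X,M;\Z)$ are all positive. Some positive multiple of $[\Delta]+\tau_t$ contains a positive holomorphic chain if and only if $t\in S$.}

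\medskip
There is also a consequence for the Plateau problem. On a compact Riemannian manifold let $\|\tau\|_\Z$ and $\|\tau\|_\R$ be the least masses of integral and of real cycles in an integral class $\tau$. Federer [F$_2$] proved that $\|m\tau\|_\Z/m\to\|\tau\|_\R$. We call $\tau$ {\bf stable} if this limit is attained for some $m\ge1$ (cf.\ [L]).

\head{THEOREM 1.5} {\sl If $S$ is undecidable, the manifold and the classes constructed for Theorem 1.1 have the following properties.

\smallskip
(1) For any K\"ahler metric on $X$, no algorithm decides whether $\tau_t$ is stable.

\smallskip
(2) For $t\in S$ let $m(t)$ be the least $m\geq1$ such that $m\tau_t$ contains a positive holomorphic chain. Then $m(t)$ is bounded by no computable function on $\Z$.}

\medskip
These results rest on a family of algebraic manifolds whose compact curves detect the integers.

\head{THEOREM 1.6} {\sl For each $n\ge1$ there is a smooth morphism $U\to\C^n$ of quasi-projective manifolds, defined over $\Q$, whose fibre over $w$ contains a compact complex curve if and only if $w\in\Z^n$. Consequently no algorithm decides whether a smooth quasi-projective variety over $\Q$ contains a compact complex curve.}

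\medskip
We turn to the second part. On an elementary manifold a class in $H_{2p}(X;\R)$ is {\bf big} if it is interior to the pseudoeffective cone. On any projective variety a class in $H^{2p}(X;\R)$ is {\bf nef} if it is non-negative on every subvariety of dimension $p$. Thus the nef classes are the linear inequalities satisfied by all positive holomorphic chains. For $p\geq2$ these cones have been studied in [DELV] and [FL], and they are known to behave quite differently from the cones of curves and divisors.

\head{THEOREM 1.7} {\sl Let $S\subset\Z$ be recursively enumerable and let $p\ge2$. There exist an elementary manifold $X$, a quadratic family of effective classes $\sigma_t\in H_{2p}(X;\Z)$, and a quadratic family $\nu_t\in H^{2p}(X;\Z)$ such that
$$\sigma_t\ \text{is big}\quad\Longleftrightarrow\quad t\in S\quad\Longleftrightarrow\quad \nu_t\ \text{is not nef}.$$
In particular, there is an elementary manifold on which both bigness and nefness are undecidable.}

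\head{Remark 1.8} Decision problems for the positivity of line bundles are discussed by Yasuda [Y]. We know of no earlier undecidability theorem for cones of cycles.

Our proofs start from Hilbert's tenth problem. The representation of integers by endomorphisms of an elliptic curve goes back to Denef [De]. Elliptic curves were used by Kim and Roush [KR] to prove that the existence of rational sections is undecidable, and by Poonen [P], who blows up their powers, for a problem about automorphisms. In those problems one looks for a map with a prescribed source. Here subvarieties of every degree and genus compete, and only their homology classes may be used to select among them.

Theorem 1.6 builds on Serre's example of a non-affine surface without compact curves [Ha, VI.3.2]. A quasi-projective variety with a countably infinite set of compact curves was found by Lesieutre and Ottem [LO]. The statement about nefness has a combinatorial precedent in the work of Hatami and Norine [HN] on inequalities between graph densities.

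\sect{2. Three Tools}
In this section we collect the material common to both parts. A variety is reduced, but it may be reducible or disconnected. The word ``curve'' means an irreducible compact complex curve, and $\Q$-cycles are cycles with rational coefficients.

\sub{Diophantine Sets}

We use the theorem of Davis, Putnam, Robinson and Matiyasevich [M], [Da]: {\sl for every recursively enumerable $S\subset\Z$ there is a polynomial $f$ with integer coefficients such that $t\in S$ if and only if $f(t,w)=0$ for some integer vector $w$.}

\head{Lemma 2.1} {\sl For such a set $S$ there are finitely many integral quadratic forms $q_j$ in variables $v=(v_0,\dots,v_n)$ with the following properties.

\smallskip
(1) $t\in S$ if and only if the $q_j$ have a common zero $v\in\Z^{n+1}$ with $v_0=1$ and $v_1=t$.

\smallskip
(2) The only rational common zero with $v_0=0$ is $v=0$.}

\pf Introduce a new unknown for each multiplication needed to evaluate $f$. This replaces $f=0$ by equations of degree at most two in unknowns $v_1=t,v_2,\dots,v_k$. Homogenize them to degree two with $v_0$. Then add six unknowns $x,y,s_1,\dots,s_4$ and the equations
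$$x^2-2y^2=v_0^2,\qquad x^2=v_1^2+\dots+v_k^2+s_1^2+\dots+s_4^2 .$$
Pell's equation has arbitrarily large solutions, and every non-negative integer is a sum of four squares. So each integer solution of the old system with $v_0=1$ extends to the new one, which gives (1). A rational solution with $v_0=0$ has $x=y=0$, and then all its coordinates vanish.\qed

\sub{Powers of an Elliptic Curve}

Fix an elliptic curve $E=\C/\Lambda$, defined over $\Q$, without complex multiplication. Let $z_0,\dots,z_n$ be the coordinates on $E^{n+1}$. For $a\in\Z^{n+1}$ put $\varphi_a=\sum a_iz_i:E^{n+1}\to E$. The class of a point of $E$ is a multiple of $dz\wedge d\bar z$. Its pull-back by $\varphi_a$ therefore has the form $\sum a_ia_j\theta_{ij}$, where the $\theta_{ij}=\theta_{ji}$ are rational divisor classes. The class $\sum\theta_{ii}$ is ample.

If $Z$ is a one-dimensional $\Q$-cycle on a projective variety mapping to $E^{n+1}$, we define the rational symmetric matrix
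$$Q(Z)=(\theta_{ij}\cdot Z).$$
For a curve $C$ we have
$$a^TQ(C)\,a=\deg(\varphi_a|_C),\eqno(2.1)$$
where a constant map has degree zero. Hence $Q(Z)$ is positive semidefinite when $Z$ is effective.

For a primitive vector $v\in\Z^{n+1}$ let $E_v$ be the image of the embedding $z\mapsto zv$ of $E$. Then $Q(E_v)=vv^T$. By completing squares one sees that {\sl every rational positive semidefinite matrix equals $Q(Z)$ for an effective $\Q$-cycle $Z$ on $E^{n+1}$.}

Finally, {\sl every one-dimensional complex subtorus of $E^{n+1}$ is some $E_v$.} Indeed, it is isogenous to $E$, so it is the image of a homomorphism $E\to E^{n+1}$, and ${\rm End}(E)=\Z$.

\sub{Embedding in an Elementary Manifold}

The next result lets us work on singular and disconnected varieties, and keep track of selected intersection numbers only. We write line bundles additively.

\head{Proposition 2.2} {\sl Let $Y$ be a projective variety of positive dimension. Let $H_0$ be a globally generated line bundle on $Y$, let $H_1,\dots,H_k$ be very ample ones, with $k\geq1$, and suppose that all are defined over $\Q$. Fix an integer $s\geq1$. Then $Y$ embeds in an elementary manifold $X$ so that:

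\smallskip
(1) $H_0,\dots,H_k$ extend to globally generated line bundles on $X$, whose classes form a basis of $H^2(X;\Z)$ and generate the cohomology ring;

\smallskip
(2) the base locus of $H_0-s(H_1+\dots+H_k)$ on $X$ is contained in $Y$.}

\pf Use $H_1,\dots,H_k$ to embed $Y$ in a product $P$ of $k$ projective spaces, and write $\cO(d)$ for $\cO_P(d,\dots,d)$. Regard $H_0$ as a sheaf on $P$ supported on $Y$, and choose a surjection $\cO^a\to H_0$ with kernel $\mathcal K$. For large $d$ the sheaf $\mathcal K(d)$ is generated by sections $f_1,\dots,f_r\in H^0(\cO(d))^a$. At any point of $P$ the solutions $x\in\C^a$ of the equations $f_i\cdot x=0$ form the dual of the fibre of $H_0$. This is zero off $Y$, and along $Y$ it is a line subbundle isomorphic to $-H_0$.

Let $m_0,\dots,m_N$ be the monomial basis of $H^0(\cO(d+s))$, and define
$$\Phi:\cO^a\oplus\cO(-s)^{r+N}\longrightarrow\cO(d)^r,\qquad
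\Phi_i(x,y)=f_i\cdot x+\sum_{l=0}^N m_l\,y_{i+l}.$$
At a given point let $m_l$ be the first monomial which does not vanish. The columns belonging to $y_{1+l},\dots,y_{r+l}$ then form an invertible triangular matrix. So $\Phi$ is everywhere surjective, and its kernel is a vector bundle of rank $a+N\geq2$.

Let $X$ be the bundle of lines in this kernel. Let $H_0$ on $X$ be the dual of the tautological bundle, and pull back $H_1,\dots,H_k$ from $P$. The dual of $\ker\Phi$ is a quotient of $\cO^a\oplus\cO(s)^{r+N}$, so $H_0$ is globally generated. The rest of (1) is the projective bundle formula. The coordinates $y_j$ are sections of $H_0-s(H_1+\dots+H_k)$. By the first paragraph their common zero set in $X$ is a copy of $Y$, on which $H_0$ restricts to the given bundle.\qed

\sect{3. Compact Curves and Integer Points}
In this section we construct the basic family and prove Theorem 1.6. Let $A=E^{n+1}$ with $n\geq1$. The action
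$$\lambda\cdot(z,s,u)=(z+\lambda,\ s,\ u+s\bar\lambda),\qquad\lambda\in\Lambda^{n+1},$$
on $\C^{n+1}\times\C\times\C^{n+1}$ defines a holomorphic, hence algebraic, vector bundle $\mathcal V$ on $A$. It is an extension of $\cO$ by the trivial subbundle $\cO^{n+1}=\{s=0\}$. The components of its extension class are the pull-backs, by the $z_i$, of a single element of the line $H^1(E,\cO)$. After rescaling $s$, the extension is thus defined over $\Q$.

Regard a point $w\in\PP^n$ as a line in $\C^{n+1}$. On $A\times\PP^n$ we have the subbundles $\cO_{\PP^n}(-1)\subset\cO^{n+1}\subset\mathcal V$. Let $B$ be the bundle of lines in $\mathcal V/\cO_{\PP^n}(-1)$, and let $D\subset B$ be the divisor $\{s=0\}$. A subscript $w$ will denote the fibre over $w\in\PP^n$. The open set $B_w-D$ is the commutative complex Lie group
$$G_w=\bigl(\C^{n+1}\times(\C^{n+1}/w)\bigr)\big/\{(\lambda,\bar\lambda):\lambda\in\Lambda^{n+1}\}.$$
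We have $D_w=A\times\PP(\C^{n+1}/w)$, and $\cO(D)$ restricts there to the hyperplane bundle of the second factor. It follows that
$$D\cdot C\geq0\quad\text{for every curve }C\subset B_w.\eqno(3.1)$$

If $w=\C v$ with $v\in\Z^{n+1}$ primitive, then $z\mapsto(zv,0)$ descends to a map $E\to G_w$, because $\bar\lambda v\in w$ for $\lambda\in\Lambda$. Its image $\widehat E_v$ projects isomorphically onto $E_v$.

\head{Lemma 3.1} {\sl If $G_w$ contains a curve $C$, then $w=\C v$ for a primitive integer vector $v$, and $C$ is a translate of $\widehat E_v$.}

\pf The map $u-\bar z:G_w\to\C^{n+1}/w$ is well defined and pluriharmonic. It is therefore constant on the normalization of $C$, where we get $du=d\bar z$ modulo $w$. One side has type $(1,0)$ and the other has type $(0,1)$, so both vanish. Thus $C$ lies in a coset of the one-parameter subgroup with tangent line $\bar w\times0$.

A non-constant holomorphic map from a compact Riemann surface to a connected Riemann surface is onto. So this subgroup is compact and $C$ is the whole coset. The projection of the subgroup to $A$ is a subtorus with tangent line $\bar w$. Hence $\bar w=\C v$ with $v$ primitive, and since $v$ is real, $w=\C v$.\qed

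So far the curves detect rational points. To single out integer points, let $o_w$ be the identity of $G_w$, and let $\widetilde B\to B$ be the blow-up of the section $w\mapsto o_w$. Denote the exceptional divisor by $F$. The fibre $\widetilde B_w$ is the blow-up of $B_w$ at $o_w$. The centre is disjoint from $D$, and (3.1) remains true on $\widetilde B_w$. Let $C_v$ be the strict transform of $\widehat E_v$, and set
$$L=\theta_{00}-2F.$$
Since $\widehat E_v$ is smooth at $o_w$,
$$Q(C_v)=vv^T,\qquad D\cdot C_v=0,\qquad L\cdot C_v=v_0^2-2.\eqno(3.2)$$

\head{Lemma 3.2} {\sl Suppose that a curve $C\subset\widetilde B_w$ satisfies $D\cdot C=0$ and $L\cdot C<0$. Then $w=\C v$ and $C=C_v$ for a primitive integer vector $v$ with $|v_0|\leq1$.}

\pf Since $\theta_{00}\cdot C\ge0$, we have $F\cdot C>0$. Curves in the projective space $F_w$ meet $F$ negatively. So $C$ is the strict transform of a curve through $o_w$. That curve is not contained in $D$ and has intersection number zero with $D$. It therefore lies in $G_w$, and Lemma 3.1 and (3.2) apply.\qed

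\head{Proof of Theorem 1.6} Identify $\C^n$ with the chart $\{v_0\ne0\}$ of $\PP^n$. Over this chart, remove from $\widetilde B$ the divisor $D$ and the strict transform of the smooth divisor $\{z_0=0\}$. Let $U$ be what remains.

Suppose that $C\subset U_w$ is a curve. The set $F\cap U_w$ is the complement of a hyperplane in $F_w$, so $C\not\subset F$. By Lemma 3.1 the image of $C$ in $G_w$ is a translate of $\widehat E_v$, where $w=\C v$ and $v_0\neq0$. This translate meets $\{z_0=0\}$ in $v_0^2$ distinct points. All points of $\{z_0=0\}$ other than $o_w$ have been removed. Hence $v_0=\pm1$, which says that $w\in\Z^n$. Conversely, if $v_0=1$, then $\widehat E_v$ meets $\{z_0=0\}$ only at $o_w$, and transversally. So $C_v\subset U_w$.

Now let $f(t,w)$, $w\in\C^n$, define an undecidable set $S$. Given $t$, one can compute a partition of $\{w:f(t,w)=0\}$ into finitely many smooth locally closed varieties, by taking successive singular loci. Their preimages in $U$ are smooth and quasi-projective. Every curve in $U$ lies in a fibre. So one of these preimages contains a curve exactly when $t\in S$.\qed

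\sect{4. Effective Classes}
In this section we prove Theorems 1.1, 1.4 and 1.5. The difficulty is that the size of an integer solution $v$ is unknown. A fixed class can therefore contain $C_v$ only with a small and unknown weight $\varepsilon$, and we must express the strict inequality $\varepsilon>0$ by linear equations. For this we adapt a familiar example from semidefinite programming, a linear matrix inequality whose only solution is $\sqrt2$.

\sub{A Linear System for Cycles}

Let $W\subset\PP^n$ be the zero set of the forms of Lemma 2.1, and let $\widetilde B_W$ be its preimage in $\widetilde B$. Let $h$ be the pull-back to $\widetilde B_W$ of the hyperplane class of $\PP^n$. Consider the disjoint union
$$Y=\widetilde B_W\ \sqcup\ E^2\ \sqcup\ E^4\ \sqcup\ \PP^1 .$$
Fix an ample class $\Theta$ on $Y$, defined over $\Q$, which is $\sum\theta_{ii}$ on $E^2$ and on $E^4$ and has degree one on $\PP^1$. Write a one-dimensional $\Q$-cycle on $Y$ as $Z=Z_1+Z_2+Z_3+Z_4$, according to the four pieces. Put $R=Q(Z_3)$, a matrix with indices $0,\dots,3$. For $t\in\Z$ consider the following eleven equations:
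$$h\cdot Z_1=0,\qquad D\cdot Z_1=0,\eqno(4.1)$$
$$Q_{ij}(Z_1)+Q_{ij}(Z_2)=t^{i+j}\qquad(0\le i\le j\le1),\eqno(4.2)$$
$$R_{00}=1,\qquad R_{22}-R_{01}=0,\qquad R_{33}-2R_{01}=0,\qquad R_{23}=2,\eqno(4.3)$$
$$R_{11}+L\cdot Z_1=2,\eqno(4.4)$$
$$\Theta\cdot Z=t^2+10.\eqno(4.5)$$

\head{Proposition 4.1} {\sl (1) Every effective solution $Z$ has a component $C_v$, where $v$ is an integer zero of the $q_j$ with $v_0=1$ and $v_1=t$.

\smallskip
(2) If $t\in S$, there is an effective solution.

\smallskip
(3) For every $t$ and every rational $\varepsilon\in(0,\frac14]$, there is an effective solution of the system in which the right side of (4.4) is changed to $2+\varepsilon$.}

\pf (1) Set $x=R_{01}$. Two principal minors of the semidefinite matrix $R$ give
$$x^2\le R_{11}=2-L\cdot Z_1\qquad\text{and}\qquad 2x^2\geq4 .$$
Since $x$ is rational, $x^2>2$. Hence $L\cdot Z_1<0$.

The class $h$ is nef, so by (4.1) every component of $Z_1$ lies in a fibre $\widetilde B_w$ with $w\in W$. By (3.1) and (4.1) every component has intersection number zero with $D$. One of them meets $L$ negatively, and by Lemma 3.2 it is a curve $C_v$ with $\C v\in W$ and $|v_0|\le1$. Lemma 2.1(2) excludes $v_0=0$, so we may take $v_0=1$.

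Now evaluate the $2\times2$ matrix identity (4.2) on the vector $(t,-1)$. The right side gives zero. On the left each component contributes a non-negative number, and $C_v$ contributes a positive multiple of $(t-v_1)^2$. Thus $v_1=t$.

(2) and (3) For rational $\varepsilon\in(0,\frac14]$ choose a rational $x>0$ with $2<x^2\leq2+\varepsilon$. The block diagonal matrix
$$\begin{pmatrix}1&x\\x&2+\varepsilon\end{pmatrix}\oplus\begin{pmatrix}x&2\\2&2x\end{pmatrix}$$
is positive semidefinite and has trace less than $8$. Choose an effective $Z_3$ with this matrix.

For (3) take $Z_1=0$ and $Z_2=E_{(1,t)}$. For (2) let $v=(1,t,\dots)$ be an integer zero of the $q_j$. Choose $\varepsilon$ so small that $\varepsilon\,\Theta\cdot C_v\le1$, and take
$$Z_1=\varepsilon\,C_v,\qquad Z_2=(1-\varepsilon)E_{(1,t)} .$$
By (3.2) the first ten equations hold in each case. Moreover $\Theta\cdot(Z_1+Z_2+Z_3)<t^2+10$, so (4.5) is met by a positive multiple $Z_4$ of $\PP^1$.\qed

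\head{Proof of Theorem 1.1} Suppose first that $p=1$. The left sides of (4.1)--(4.5) are the intersection numbers of $Z$ with rational divisor classes $L_1,\dots,L_{10},\Theta$ on $Y$. For suitable positive integers $c,c'$ the classes
$$H_i=c(L_i+c'\Theta)\quad(1\le i\le10),\qquad H_{11}=c\,\Theta$$
come from very ample line bundles. Our system is equivalent to one of the form $H_i\cdot Z=d_i(t)$, $1\le i\le 11$, where the $d_i$ are integer polynomials of degree at most two.

Apply Proposition 2.2 with $H_0$ trivial on $Y$ and $s=1$. On the resulting manifold $X$ define $\tau_t\in H_2(X;\Z)$ by
$$H_0\cdot\tau_t=0,\qquad H_i\cdot\tau_t=d_i(t)\quad(1\le i\le 11).$$
Let $C$ be a component of an effective $\Q$-cycle in this class. Since $H_0$ is nef, $H_0\cdot C=0$. If $C$ were not contained in $Y$, Proposition 2.2(2) would give $\sum_{i\geq1}H_i\cdot C\le0$. Then every $H_i\cdot C$ would vanish and $C$ would be homologous to zero, which is impossible.

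The effective $\Q$-cycles in $\tau_t$ are therefore exactly the effective solutions of (4.1)--(4.5). By Proposition 4.1(1) and (2), they exist if and only if $t\in S$. Letting $\varepsilon\to0$ in Proposition 4.1(3) shows that every $\tau_t$ is pseudoeffective.

For $p>1$ use the classes $\tau_t\times[\PP^{p-1}]$ on the elementary manifold $X\times\PP^{p-1}$. They are pseudoeffective. An effective cycle in $m\tau_t$ gives one in $m\tau_t\times[\PP^{p-1}]$ by taking the product. The converse follows by intersecting with $X\times\{y\}$ for a general point $y$.\qed

\sub{Relative Classes and Mass Minimization}

We need King's theorem [K]: {\sl a $d$-closed, positive, rectifiable current of bidimension $(p,p)$ with integer multiplicities is a positive holomorphic chain.}

\head{Proof of Theorem 1.4} Both $\Delta$ and $\tau_t$ are non-negative on closed forms with weakly positive $(p,p)$-component, so their sum is positive. If $Z$ is an effective cycle in $m\tau_t$, then $m\Delta+Z$ is a positive holomorphic chain in $m([\Delta]+\tau_t)$.

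Conversely, let $T$ be a positive holomorphic chain in this class, so that $dT=mM$. Lemma 2.8(2) of [HL] states that if $M$ locally divides a complex $p$-manifold into two sides, then a positive current with boundary $mM$ locally dominates $m$ times the side whose oriented boundary is $M$. Thus $T\geq m\Delta$ near a point of $M$. The interior of $\Delta$ is an irreducible subvariety of $X-M$, so it is a component of $T$ of multiplicity at least $m$.

The current $T-m\Delta$ is therefore positive, closed and rectifiable. By the theorems of King and Chow it is an effective algebraic cycle. Its class is $m\tau_t$, since $H_{2p}(X)\to H_{2p}(X,M)$ is injective. Hence $t\in S$.\qed

\head{Proof of Theorem 1.5} (1) Let $\omega$ be the K\"ahler form. By Wirtinger's inequality every cycle $T$ has mass at least $T(\omega^p/p!)$, and a rectifiable cycle gives equality exactly when it is positive of bidimension $(p,p)$ [F$_1$]. So $\|\tau\|_\R=\tau(\omega^p/p!)$ for effective classes $\tau$, and by continuity for all the $\tau_t$. The minimum defining $\|m\tau_t\|_\Z$ is attained [F$_1$]. By King's theorem it equals $m\|\tau_t\|_\R$ if and only if $m\tau_t$ contains a positive holomorphic chain. Thus $\tau_t$ is stable exactly when $t\in S$.

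(2) By the last paragraph of the proof of Theorem 1.1 we may assume that $p=1$. An effective integral cycle in $m\tau_t$ has a component $C_v$ as in Proposition 4.1(1), and $\Theta\cdot C_v\le m(t^2+10)$. Choose a constant $c$ for which $c\,\Theta-\sum\theta_{ii}$ is ample on $\widetilde B_W$. Then
$$|v|^2=\tr Q(C_v)\le c\,m\,(t^2+10).$$
A computable bound for $m(t)$ would allow us to decide whether $t\in S$ by a finite search.\qed

\sect{5. Nef and Big Classes}
To prove that a class is nef we must control every surface, and not only those in a prescribed class. The proof of Theorem 1.7 has three steps. We first encode $S$ in an inequality for products of two curves. The Hodge index theorem then extends the inequality to all surfaces. Finally we pass to an elementary manifold on which this inequality decides the bigness of a class.

\sub{Products of Curves}

Take $n$ and the $q_j$ from Lemma 2.1. Let $\widetilde A$ be the blow-up of $E^{n+1}$ at the origin, and let $F$ now denote its exceptional divisor. For a curve $C\subset\widetilde A$ write
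$$Q=Q(C),\qquad d=Q_{00},\qquad\mu=F\cdot C.$$
The same letters with primes refer to a second curve $C'$. For $a\neq0$ the divisor $\varphi_a^*(0)-F$ is effective. So by (2.1),
$$a^TQa\geq\mu\quad\text{whenever $\varphi_a$ is non-constant on $C$.}\eqno(5.1)$$
In particular $\tr Q\geq\mu$ for $C\not\subset F$. This also holds for $C\subset F$, where $\mu<0$.

To an integral bilinear form $b(v,v')=\sum b_{ij}v_iv'_j$ we attach the class
$$\langle b\rangle=\sum b_{ij}b_{kl}\ \theta_{ik}\times\theta_{jl}\ \in\ H^4(\widetilde A\times\widetilde A;\Q).$$
Its value on $C\times C'$ is bilinear in $Q$ and $Q'$. It equals $b(v,v')^2$ when $Q=vv^T$ and $Q'=v'v'^T$, and hence it is always non-negative. Let $\mathcal B_t$ be the list of forms
$$v_0v_i'-v_iv_0'\quad(1\le i\le n),\qquad (v_1-tv_0)v_0',\qquad q_j(v+v')-q_j(v)-q_j(v'),$$
and define
$$\gamma_t=4\Bigl\{\sum_{b\in\mathcal B_t}\langle b\rangle+(\theta_{00}-F)\times\theta_{00}+\theta_{00}\times(\theta_{00}-F)\Bigr\}-\theta_{00}\times\theta_{00}.\eqno(5.2)$$

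\head{Lemma 5.1} {\sl The class $\gamma_t$ is negative on some product of curves $C\times C'$ if and only if $t\in S$.}

\pf Suppose $t\in S$, and let $v=(1,t,\dots)$ be an integer zero of the $q_j$. Take both curves to be the strict transform of $E_v$. Then $d=\mu=1$ and $\gamma_t\cdot(C\times C')=-1$.

Conversely, suppose that $\gamma_t\cdot(C\times C')<0$. The first $n$ forms of $\mathcal B_t$ contribute
$$\sum_{i=1}^n\bigl(d\,Q'_{ii}-2Q_{0i}Q'_{0i}+d'Q_{ii}\bigr)\eqno(5.3)$$
to the braces in (5.2). If $d=0$, then all $Q_{0i}$ vanish, and we get $\gamma_t\cdot(C\times C')\geq4d'(\tr Q-\mu)\geq0$. So $d>0$, and in the same way $d'>0$. By (5.1), $\mu\le d$ and $\mu'\le d'$. Every term within the braces is now non-negative on $C\times C'$, and their sum is less than $dd'/4$.

Put $x_i=Q_{0i}/d$ and $e_i=Q_{ii}/d-x_i^2\geq0$, and likewise for $C'$. Then (5.3) equals
$$dd'\sum_{i=1}^n\bigl(e_i+e_i'+(x_i-x_i')^2\bigr).$$
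We conclude that
$$e_i<\tfrac14,\qquad|x_i-x_i'|<\tfrac12,\qquad\mu>\tfrac34d.$$
Let $k_i$ be an integer nearest to $x_i$. The degree of $z_i-k_iz_0$ on $C$ is
$$d\bigl(e_i+(x_i-k_i)^2\bigr)<\tfrac12d<\mu .$$
By (5.1) this map is constant on $C$. As this holds for each $i$, we have $Q=d\,vv^T$ with $v=(1,k_1,\dots,k_n)$.

The same argument gives $Q'=d'v'v'^T$ for an integer vector $v'$ with $v'_0=1$. Since $|x_i-x_i'|<\frac12$, we have $v'=v$. For each $b\in\mathcal B_t$ the integer $b(v,v)$ now satisfies $b(v,v)^2<\frac14$, so it is zero. Thus $v_1=t$ and all the $q_j(v)$ vanish.\qed

\sub{From Products to Arbitrary Surfaces}

\head{Lemma 5.2} {\sl Let $\Theta$ be an ample class on a projective manifold $Y$, and let $D_1,\dots,D_m$ be rational divisor classes such that all $\Theta\pm D_i$ are nef. Suppose that $\gamma=\sum c_{ij}D_i\times D_j$ is non-negative on every product of two curves. Then
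$$\gamma+\kappa\,(\Theta^2\times1+1\times\Theta^2)$$
is nef on $Y\times Y$ for every $\kappa\geq4\sum|c_{ij}|$.}

\pf Let $V\subset Y\times Y$ be an irreducible surface. We compute on a resolution of $V$. Unprimed classes are pulled back from the first factor and primed classes from the second. Put
$$\rho=\Theta\cdot\Theta'\ge0,\qquad\delta=\Theta^2+\Theta'^2\ge0 .$$
We must show that $\gamma\cdot V\geq-\kappa\delta$. Since nef divisors have non-negative products, the numbers $D_i\cdot D_j'$, $D_i\cdot\Theta'$ and $\Theta\cdot D_j'$ are at most $\rho$ in absolute value. This settles the case $\rho=0$.

Suppose $\rho>0$, and set $x_i=D_i\cdot\Theta'/\rho$ and $y_j=\Theta\cdot D'_j/\rho$. These numbers lie in $[-1,1]$. We claim that
$$|D_i\cdot D_j'-\rho\,x_iy_j|\le4\delta.\eqno(5.4)$$
Let $u=D_i-x_i\Theta$ and $u'=D_j'-y_j\Theta'$. Then $u\cdot\Theta'=u'\cdot\Theta=0$, and the left side of (5.4) is $|u\cdot u'|$. Both classes $2\Theta\pm u$ are nef. Adding their squares, and then multiplying each by $\Theta$, we find
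$$-u^2\le4\Theta^2,\qquad|u\cdot\Theta|\le2\Theta^2 .$$
The same holds with primes. The class $K=\Theta+\Theta'$ has $K^2=2\rho+\delta>\delta$, and $|(u\pm u')\cdot K|\le2\delta$. The Hodge index theorem gives
$$(u\pm u')^2\le\frac{\bigl((u\pm u')\cdot K\bigr)^2}{K^2}\le4\delta .$$
Therefore $2|u\cdot u'|\le4\delta-u^2-u'^2\le8\delta$, which proves (5.4).

Let $\beta$ be the image of the curve class $\Theta'\cdot V$ in the first factor, and let $\beta'$ be the image of $\Theta\cdot V$ in the second. Both are effective, and $D_i\cdot\beta=\rho x_i$, $D_j\cdot\beta'=\rho y_j$. By hypothesis
$$\rho^2\sum c_{ij}x_iy_j=\gamma\cdot(\beta\times\beta')\geq0 .$$
Together with (5.4) this yields $\gamma\cdot V\ge-4\delta\sum|c_{ij}|$.\qed

Apply this lemma to $\widetilde A$, with the $\theta_{ij}$ and $F$ as the classes $D_i$ and with $\Theta$ sufficiently ample. The coefficients of $\gamma_t$ are polynomials in $t$ of degree at most two. The classes $\Theta^2\times1$ and $1\times\Theta^2$ vanish on products of curves. Lemmas 5.1 and 5.2 therefore give the following.

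\head{Proposition 5.3} {\sl For a sufficiently large integer $\kappa$, independent of $t$, the class
$$\eta_t=\gamma_t+\kappa(1+t^2)(\Theta^2\times1+1\times\Theta^2)$$
is nef on $\widetilde A\times\widetilde A$ if and only if $t\notin S$.}

\sub{From Nef Classes to Big Classes}

Let
$$Y_0=(\widetilde A\times\widetilde A)\ \sqcup\ (E^2\times\PP^1).$$
Extend $\eta_t$ to the second component as the nef class $(\theta_{11}-2t\theta_{01}+t^2\theta_{00})\times[{\rm pt}]$. Write $\eta_t=\eta^{(0)}+t\eta^{(1)}+t^2\eta^{(2)}$. For real numbers $g_i$ and primitive $v\in\Z^2$ we have
$$\Bigl(\sum g_i\eta^{(i)}\Bigr)\cdot(E_v\times\PP^1)=g_0v_1^2-2g_1v_0v_1+g_2v_0^2.\eqno(5.5)$$

Each $\eta^{(i)}$ is a sum of products of two rational divisor classes. So there are very ample bundles $H_1,\dots,H_l$ on $Y_0$, defined over $\Q$, and rational quadratic forms $P_i$ with $\eta^{(i)}=P_i(H_1,\dots,H_l)$. Extend this list to $H_1,\dots,H_k$, $k=l+6$, by six copies of $H_1$, which we also call $H_i^+$ and $H_i^-$ for $i=0,1,2$. Let $H_0$ be trivial on $Y_0$.

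Now treat $H_0,\dots,H_k$ as independent variables, and put $H=H_1+\dots+H_k$. Define three quadratic forms by
$$N_i=P_i+(H_i^+)^2-(H_i^-)^2+\epsilon_iH_0H,\qquad(\epsilon_0,\epsilon_1,\epsilon_2)=(1,0,1).$$
On $Y_0$ the form $N_i$ gives the class $\eta^{(i)}$. For a quadratic form $G$ in these variables, we write $G(c,c')$ for its polar bilinear form on $\R^{k+1}$.

\head{Lemma 5.4} {\sl There are finitely many pairs $(c,c')$ of vectors with positive integer entries such that a real quadratic form $G$ satisfies $G(c,c')=0$ for all these pairs if and only if $G$ is a linear combination of $N_0,N_1,N_2$.}

\pf Consider all pairs of positive rational vectors on which the three $N_i$ vanish, and suppose that $G$ vanishes on all of them. It suffices to prove that $G$ lies in the span of the $N_i$. Finitely many of these linear conditions on $G$ then imply the rest, and we may clear denominators.

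Let $x_i$ and $y_i$ be the coordinates of $c$ corresponding to $H_i^+$ and $H_i^-$, and let $e_i^\pm$ be the corresponding basis vectors. Both $H_0$ and $H$ vanish on the difference of any two of these vectors. Hence
$$N_m(c,e_i^+-e_i^-)=\delta_{mi}(x_i+y_i),\qquad N_m(c,e_i^+-e_j^+)=\delta_{mi}x_i-\delta_{mj}x_j.\eqno(5.6)$$
The vector $c^*=\sum(e_i^++e_i^-)$ satisfies $N_m(c^*,c^*)=0$. If $c$ is a positive rational vector close to $c^*$, then
$$c'=c-\sum_i\frac{N_i(c,c)}{x_i+y_i}\,(e_i^+-e_i^-)$$
is positive, and $N_m(c,c')=0$ for all $m$. The common kernel of the $N_m(c,\cdot)$ thus meets the open positive orthant, so it is spanned by positive rational vectors. It follows that
$$G(c,\cdot)=\sum_m g_m(c)\,N_m(c,\cdot)$$
for a Zariski dense set of vectors $c$.

By (5.6), $g_i(c)$ is a linear form divided by $x_i+y_i$, and $g_i(c)x_i-g_j(c)x_j$ is a linear form. Taking $j\ne i$ shows that $g_i$ has no pole along $x_i+y_i=0$. So each $g_i$ is constant.\qed

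\head{Proof of Theorem 1.7} Suppose first that $p=2$. For each pair $(c,c')$ of Lemma 5.4, add to $Y_0$ a disjoint copy $\Pi$ of $\PP^1\times\PP^1$, and define $H_j$ on it to be $\cO(c_j,c'_j)$ for $0\le j\le k$. Call the resulting variety $Y$. For any quadratic form $G$ we have
$$G(H_0,\dots,H_k)\cdot\Pi=2\,G(c,c').\eqno(5.7)$$

Put $\nu_t=N_0+tN_1+t^2N_2$. We can write
$$\nu_t=(1+t^2)H_0H+\sum_{i,j\geq1}r_{ij}(t)H_iH_j,$$
where $|r_{ij}(t)|\le s(1+t^2)$ for some integer $s\geq 1$ independent of $t$. Apply Proposition 2.2 to $Y$ with this $s$. On the resulting manifold $X$,
$$\nu_t=(1+t^2)(H_0-sH)H+\sum_{i,j\geq1}\bigl(r_{ij}(t)+s(1+t^2)\bigr)H_iH_j .$$
On an irreducible surface not contained in $Y$, the bundle $H_0-sH$ has a non-zero section and all the $H_i$ are nef. So $\nu_t$ is non-negative on every such surface. It vanishes on the surfaces $\Pi$, and it restricts to $\eta_t$ on $Y_0$. By Proposition 5.3, $\nu_t$ is nef if and only if $t\notin S$.

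Now define the effective classes
$$\sigma_t=[E_{(1,t)}\times\PP^1]+\sum[\Pi].$$
They form a quadratic family, since the map $z\mapsto(z,tz)$ acts on $H_1$ by an integer matrix which is affine in $t$. By (5.5) and (5.7), $\nu_t\cdot\sigma_t=0$ and $\nu_t\ne0$. So if $t\notin S$, the class $\sigma_t$ is not big.

Suppose that $t\in S$. To prove that $\sigma_t$ is big we must show that every nef class $G\in H^4(X;\R)$ with $G\cdot\sigma_t=0$ is zero. By Proposition 2.2(1), $G$ is given by a quadratic form in $H_0,\dots,H_k$. Being nef, it vanishes on each summand of $\sigma_t$. By (5.7) and Lemma 5.4 we have $G=\sum g_iN_i$.

The binary form (5.5) is then positive semidefinite and vanishes at $(1,t)$. So it equals $g_0(v_1-tv_0)^2$ with $g_0\geq0$, which means that $G=g_0\nu_t$. Since $\nu_t$ is not nef, $g_0=0$. Multiplying the $N_i$ by a common denominator makes $\nu_t$ a quadratic family of integral classes, and completes the case $p=2$.

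For $p>2$ set $m=p-2$. Then
$$H_{2p}(X\times\PP^m)=\bigoplus_{j=0}^m H_{2(p-j)}(X)\times[\PP^j].$$
For $j<m$ choose a big effective class $\beta_j\in H_{2(p-j)}(X;\Z)$, with $\beta_j=0$ if this group is zero. Define
$$\sigma'_t=\sigma_t\times[\PP^m]+\sum_{j<m}\beta_j\times[\PP^j],\qquad\nu'_t=\nu_t\times[{\rm pt}],$$
where $[{\rm pt}]\in H^{2m}(\PP^m)$. Taking products with $\PP^m$, and intersecting with a general $X\times\{y\}$, we see that $\nu_t'$ is nef if and only if $\nu_t$ is. If $t\in S$, every component of $\sigma'_t$ is big, and hence so is $\sigma'_t$. If $t\notin S$, then $\nu'_t$ is a non-zero nef class which vanishes on $\sigma'_t$.\qed

\head{Question 5.5} Our arguments leave two natural cases open. Is the nefness, or the effectivity, of a {\sl divisor} class decidable? Is pseudoeffectivity decidable in any dimension? On the second question Theorems 1.1 and 1.7 give no information, since all the classes $\tau_t$ and $\sigma_t$ are pseudoeffective.

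\bigskip\bigskip
\centerline{\bf References}

\begin{description}\setlength{\itemsep}{1pt}

\item[{\rm[BH]}] F. Babaee and J. Huh, {\sl A tropical approach to a generalized Hodge conjecture for positive currents}, Duke Math. J. {\bf166} (2017), 2749--2813.

\item[{\rm[Da]}] M. Davis, {\sl Hilbert's tenth problem is unsolvable}, Amer. Math. Monthly {\bf80} (1973), 233--269.

\item[{\rm[DELV]}] O. Debarre, L. Ein, R. Lazarsfeld and C. Voisin, {\sl Pseudoeffective and nef classes on abelian varieties}, Compositio Math. {\bf147} (2011), 1793--1818.

\item[{\rm[De]}] J. Denef, {\sl The Diophantine problem for polynomial rings and fields of rational functions}, Trans. Amer. Math. Soc. {\bf242} (1978), 391--399.

\item[{\rm[F$_1$]}] H. Federer, Geometric Measure Theory, Springer-Verlag, New York, 1969.

\item[{\rm[F$_2$]}] H. Federer, {\sl Real flat chains, cochains and variational problems}, Indiana Univ. Math. J. {\bf24} (1974), 351--407.

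\item[{\rm[FL]}] M. Fulger and B. Lehmann, {\sl Positive cones of dual cycle classes}, Algebraic Geometry {\bf4} (2017), 1--28.

\item[{\rm[Ha]}] R. Hartshorne, Ample Subvarieties of Algebraic Varieties, Lecture Notes in Math. {\bf156}, Springer-Verlag, 1970.

\item[{\rm[HL]}] F. R. Harvey and H. B. Lawson, Jr., {\sl Boundaries of positive holomorphic chains and the relative Hodge question}, arXiv:math/0610533.

\item[{\rm[HN]}] H. Hatami and S. Norine, {\sl Undecidability of linear inequalities in graph homomorphism densities}, J. Amer. Math. Soc. {\bf24} (2011), 547--565.

\item[{\rm[KR]}] K. H. Kim and F. W. Roush, {\sl Diophantine undecidability of $\C(t_1,t_2)$}, J. Algebra {\bf150} (1992), 35--44.

\item[{\rm[K]}] J. King, {\sl The currents defined by analytic varieties}, Acta Math. {\bf127} (1971), 185--220.

\item[{\rm[L]}] H. B. Lawson, Jr., {\sl The stable homology of a flat torus}, Math. Scand. {\bf36} (1975), 49--73.

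\item[{\rm[LO]}] J. Lesieutre and J. C. Ottem, {\sl Curves disjoint from a nef divisor}, Michigan Math. J. {\bf65} (2016), 321--332.

\item[{\rm[M]}] Yu. V. Matiyasevich, {\sl Enumerable sets are Diophantine}, Soviet Math. Dokl. {\bf11} (1970), 354--358.

\item[{\rm[P]}] B. Poonen, {\sl Automorphisms mapping a point into a subvariety}, J. Algebraic Geom. {\bf20} (2011), 785--794.

\item[{\rm[PTL]}] B. Poonen, D. Testa and R. van Luijk, {\sl Computing N\'eron--Severi groups and cycle class groups}, Compositio Math. {\bf151} (2015), 713--734.

\item[{\rm[Si]}] C. Simpson, {\sl Algebraic cycles from a computational point of view}, Theoret. Comput. Sci. {\bf392} (2008), 128--140.

\item[{\rm[Y]}] T. Yasuda, {\sl The isomorphism problem of projective schemes and related algorithmic problems}, Internat. J. Algebra Comput. {\bf33} (2023).

\end{description}

\end{document}
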